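\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\sech}{sech}

\title{Random polynomials having many real zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f_n$ be a polynomial of degree $n$ with independent, identically distributed coefficients of zero mean and unit variance. We find the logarithmic asymptotics of the probability that $f_n$ has exactly $k$ real zeros, when $k$ has the parity of $n$ and $k/\log n\to\infty$. If the coefficients take finitely many values, this probability is
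$\exp\{-(\pi^2/16+o(1))\,k^2/\log(n/k^2)\}$
for all such $k=o(\sqrt n)$, that is, up to the order of the largest possible number of real zeros. For a class of densities that includes the Gaussian and uniform ones, it is
$\exp\{-(\pi^2/16+o(1))\,k^2/\log(n/k)\}$
for all such $k=o(n)$. The two classes thus share one formula when $k=n^{o(1)}$, and separate when $k$ is a power of $n$. We also determine where the $k$ zeros lie.
\end{abstract}

\section{Introduction}

Let $a_0,a_1,\ldots$ be independent copies of a real random variable $a$ with
\begin{equation}\label{law}
\E a=0,\qquad \E a^2=1,\qquad \E e^{\lambda|a|}<\infty\quad\text{for some }\lambda>0.
\end{equation}
Write $\cN_n$ for the number of distinct real zeros of
\[
f_n(x)=\sum_{j=0}^n a_jx^j ,
\]
with $\cN_n=0$ if $f_n\equiv0$, and put $p_{n,k}=\P(\cN_n=k)$. Typically $\cN_n$ is close to $(2/\pi)\log n$. Dembo, Poonen, Shao and Zeitouni \cite{DPSZ} proved that $p_{n,k}=n^{-b+o(1)}$ for fixed $k$ of the parity of $n$, with a universal exponent $b$. Nearly all the possible values of $\cN_n$ lie on the other side of the mean, and our aim is to determine $\log p_{n,k}$ there. The answer depends on the behavior of the law of $a$ near the origin. We consider two conditions.
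\begin{itemize}
\item[(G)] (Gap.) For some $K_0$, almost surely either $a=0$ or $K_0^{-1}\le|a|\le K_0$.
\item[(D)] (Density.) $a$ has a bounded density, which is bounded below by a positive constant in a neighborhood of $0$.
\end{itemize}
Every finitely supported law satisfies (G). The Gaussian and uniform laws satisfy (D).

\begin{theorem}\label{main}
Assume \eqref{law}, and let $k=k_n\equiv n \pmod 2$ satisfy $k/\log n\to\infty$.

\noindent a) If {\rm(G)} holds and $k=o(\sqrt n)$, then
\[
\log p_{n,k}\sim-\frac{\pi^2}{16}\,\frac{k^2}{\log(n/k^2)} .
\]
b) If {\rm(D)} holds and $k=o(n)$, then
\[
\log p_{n,k}\sim-\frac{\pi^2}{16}\,\frac{k^2}{\log(n/k)} .
\]
The same formulas hold for $\log\P(\cN_n\ge k)$, with no parity restriction.
\end{theorem}

Under (G) one always has $\cN_n\le C\sqrt n$ (see \cite{BEK} or \cite[Appendix]{JN}), so both parts reach the order of the maximal value of $\cN_n$. Since the sequence $k_n$ is arbitrary, part a) contains the following counting statement. For each $\ep>0$ there is $c>0$ such that, if $n\ge2$, $k\equiv n\pmod 2$ and $c^{-1}\log n\le k\le c\sqrt n$, then the number of polynomials of degree $n$ with coefficients $\pm1$ and exactly $k$ distinct real zeros lies between the two values
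\[
2^{n+1}\exp\Big\{-(1\pm\ep)\frac{\pi^2k^2}{16\log(n/k^2)}\Big\}.
\]

The proof also locates the zeros. For real $x$ let $s(x)=1-\min(|x|,1/|x|)$.

\begin{theorem}\label{location}
In the setting of Theorem \ref{main}, let $L=\log(n/k^2)$ in part a) and $L=\log(n/k)$ in part b). Fix $0\le\alpha<\beta\le1$ and one of the intervals $(-\infty,-1)$, $(-1,0)$, $(0,1)$, $(1,\infty)$. Conditionally on $\cN_n=k$, the proportion of the real zeros which lie in this interval and satisfy
\[
e^{\alpha L}\,k/n\le s(x)\le e^{\beta L}\,k/n
\]
converges in probability to $(\beta-\alpha)/4$.
\end{theorem}

Here is a heuristic explanation of these formulas. In the variable $t$ given by $x=\tanh(t/2)$, the function $\sqrt{1-x^2}f_n(x)$ is analytic and of order one in the strip $|\Im t|<\pi/2$. Real zeros of density $\rho$ therefore force it down to size $e^{-h}$ on the real axis, where $h=\pi^2\rho/2$. For Gaussian coefficients this function resembles a stationary process with spectral density $\sech(\pi\omega)$. Bringing all its frequencies below the level $e^{-h}$ has the logarithmic cost
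\[
\frac1{2\pi}\int\Big(h-\frac{\pi|\omega|}2\Big)_+d\omega=\frac{h^2}{\pi^2}=\frac{\pi^2\rho^2}4
\]
per unit length. Spreading $k$ zeros evenly over four stretches of length $L$ then costs $\pi^2k^2/(16L)$. The degree makes each stretch end near $s=k/n$. Under (D) it may begin at $s=1$. Under (G), Jensen's formula bounds the sum of $s(x)$ over the real zeros, so it must begin near $s=1/k$.

A coupling with Gaussian coefficients cannot justify this picture. In most of our range the values of $f_n$ have to be controlled with an accuracy far finer than the contribution of a single coefficient. We work directly with the given law, by means of Theorems \ref{approx} and \ref{ball} below.

\subsection{Historical remarks}

Bloch and P\'olya \cite{BP} asked for both the average and the maximal number of real zeros of polynomials with coefficients in $\{-1,0,1\}$. The asymptotics of the mean are due to Kac \cite{Kac}, Erd\H os and Offord \cite{EO}, and Ibragimov and Maslova \cite{IM}, and the central limit theorem to Maslova \cite{Ma}. For the maximum, Borwein, Erd\'elyi and K\'os \cite{BEK} proved the bound $O(\sqrt n)$. Only in 2024 did Jacob and Nazarov \cite{JN} construct $\pm1$ polynomials with at least $c\sqrt n$ distinct real zeros. Theorem \ref{main} shows that every $k\equiv n\pmod 2$ between $c^{-1}\log n$ and $c\sqrt n$ occurs, and says how often.

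On the side of few zeros, the exponent of \cite{DPSZ} was identified as $b=3/4$ by Poplavskyi and Schehr \cite{PS} and by FitzGerald, Tribe and Zaboronski \cite{FTZ}. Ghosal and Mukherjee \cite{GM} showed that finite variance suffices when $k=0$.

On the side of many zeros, Littlewood and Offord \cite{LO} proved in 1938 that $\P(\cN_n>25\log^2n)\le12n^{-1}\log n$ for Gaussian, uniform and $\pm1$ coefficients. By Theorem \ref{main} this probability is in fact $\exp\{-(625\pi^2/16+o(1))\log^3n\}$ in all three cases. Assuming only $2+\ep$ moments, Can and Nguyen \cite{CN} obtained polynomial concentration bounds for the zeros near $\pm1$, and the bound $C\exp(-c\sqrt{\log n})$ for upward deviations of $\cN_n$ of order $\log n$. In the physics literature, Schehr and Majumdar \cite{SM} predicted that a Gaussian polynomial has $y\log n$ zeros in $[0,1]$ with probability about $n^{-\varphi(y)}$. The formula for $\varphi$ in \cite{PS} gives $\varphi(y)\sim\pi^2y^2/4$ as $y\to\infty$, which anticipates our constant. At the opposite extreme, the empirical measure of the complex zeros satisfies a large deviation principle at speed $n^2$ for suitable densities \cite{ZZ,BZ}. We know of no earlier asymptotic formula for $\log p_{n,k}$ with $\log n\ll k\ll n$, even for Gaussian coefficients. We do not determine the rates at the endpoints, where $k$ is a fixed multiple of $\log n$, or of $\sqrt n$ in part a), or of $n$ in part b).

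Several ideas are borrowed. The splitting of $f_n$ into two ends and a middle part comes from \cite{DPSZ}. The use of noise-shaping filters to approximate functions by $\pm1$ power series is due to G\"unt\"urk \cite{Gu}. Our Lemma \ref{filter} refines Newman's decomposition lemma as presented in \cite{JN}, where a Blaschke product is multiplied by a factor vanishing at $1$ to make its coefficients summable. Lemma \ref{disc} is a standard estimate of the kind used in \cite{BEK,JN}. Extracting random signs from a general law is familiar from the Kolmogorov--Rogozin inequality, and the matrix recursion of Section \ref{sec-ball} is that of recursive least squares.

\subsection{Statement of main theorems}

Always $k=k_n$ and $k/\log n\to\infty$. We treat two cases in parallel.
\begin{itemize}
\item[] {\bf Case I.} The law of $a$ is arbitrary subject to \eqref{law}, $k=o(\sqrt n)$, $L=\log(n/k^2)$, and $\cW=\{x\in\R:s(x)\le K/k\}$ for a fixed $K\ge1$.
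\item[] {\bf Case II.} The law satisfies \eqref{law} and (D), $k=o(n)$, $L=\log(n/k)$, and $\cW=\R$.
\end{itemize}
In both cases $L\to\infty$ and $k/L\to\infty$. Put $\kappa_n=\pi^2k^2/(16L)$.

\begin{theorem}\label{window}
In either case, the probability that $f_n$ has at least $k$ distinct zeros in $\cW$ is at most $e^{-(1+o(1))\kappa_n}$. If $k\equiv n\pmod2$, then with probability at least $e^{-(1+o(1))\kappa_n}$ the polynomial $f_n$ has exactly $k$ real zeros, all simple and all in $\cW$.
\end{theorem}

So the formula of Theorem \ref{main} a) holds for every law satisfying \eqref{law}, if only zeros with $s(x)\le1/k$ are counted.

For a power series $F$ we write $[z^j]F$ for its coefficients and $\|F\|_p$ for their $\ell^p$ norm. The \emph{partial sums} of $F$ are the numbers $\sum_{i\le j}[z^i]F$. The lower bound in Theorem \ref{window} rests on the following estimate for the probability that a random polynomial is exponentially close to a given one.

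\begin{theorem}\label{approx}
Suppose $\E a=0$, $\E a^2=1$ and $\E a^4<\infty$. For each $\ep>0$ there are $M,C,\delta>0$ with the following property. Let $h\ge C$, $J=\lceil Mh^2\rceil<N$, and let $d_j\in[-\delta,\delta]$ be nonrandom. With probability at least
\[
\exp\Big\{-(1+\ep)\frac{h^2}{\pi^2}\log\frac NJ-C-C\sum_jd_j^2\Big\},
\]
the polynomial $\Delta(x)=\sum_{J\le j<N}(a_j-d_j)x^j$ has its $j$-th partial sum bounded by $C\sqrt j/h$ for every $j$, and
\begin{equation}\label{approxbd}
|\Delta(x)|\le\frac{e^{-h}}{\sqrt{1-x}}+\frac{C\sqrt N}h\,x^N,\qquad 0\le x<1 .
\end{equation}
\end{theorem}

The upper bound rests on a matching small ball estimate. For distinct $x_1,\ldots,x_m\in(-1,1)$ define the energy
\[
\cE=\sum_{i<l}\log\Big|\frac{1-x_ix_l}{x_i-x_l}\Big| .
\]

\begin{theorem}\label{ball}
Let $a$ have any nondegenerate law, and let $0<\ep<1$. There are $\tau_0,C>0$ such that, if $\sum_i(1-|x_i|)\le\tau_0$ and the positive numbers $r_i$ satisfy $r_i\ge|x_i|^N$, then
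\[
\P\Big(\sqrt{1-x_i^2}\,\Big|\sum_{j<N}a_jx_i^j\Big|\le r_i\ \text{ for all }i\le m\Big)\le C^m\Big(e^{\cE}\prod_{i}r_i\Big)^{1-\ep}.
\]
If $a$ has zero mean, unit variance and a bounded density, the condition on $\sum_i(1-|x_i|)$ may be dropped.
\end{theorem}

Section \ref{sec-aux} collects deterministic lemmas. Theorem \ref{approx} is proved in Section \ref{sec-approx} and yields the lower bound of Theorem \ref{window} in Section \ref{sec-lower}. Theorem \ref{ball} is proved in Section \ref{sec-ball} and yields the upper bound in Section \ref{sec-upper}. Theorems \ref{main} and \ref{location} are deduced in Section \ref{sec-end}. Positive constants $C,c$ may depend on the law and on parameters already fixed, but not on $n$. The constant in $O(\ep)$ is absolute.

\section{Auxiliary lemmas}\label{sec-aux}

We often use summation by parts in the following form: if $F$ is divisible by $z^q$ and its partial sums are bounded by $S$, then $|F(x)|\le Sx^q$ on $[0,1)$.

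The map $\phi(t)=\tanh(t/2)$ takes the strip $|\Im t|<\pi/2$ onto the unit disc. For real $u,v$,
\begin{equation}\label{phi}
|\phi(u+iv)|^2=\frac{\cosh u-\cos v}{\cosh u+\cos v},\qquad
\frac{|1-\phi(t)^2|}{1-|\phi(t)|^2}=\frac1{\cos\Im t},\qquad
\phi(t-u)=\frac{\phi(t)-\phi(u)}{1-\phi(t)\phi(u)},
\end{equation}
and $1-|\phi(u)|=2/(e^{|u|}+1)$ lies between $e^{-|u|}$ and $2e^{-|u|}$. Let
\[
g(u)=-\log|\phi(u)|=2\sum_{l\ \rm odd}\frac{e^{-l|u|}}l,\qquad\text{so that}\qquad\int_\R g=\frac{\pi^2}2 .
\]
The function $g$ is even, and it is decreasing and convex on $(0,\infty)$. The energy of the points $\phi(t_i)$ is $\sum_{i<l}g(t_i-t_l)$.

\begin{lemma}\label{green}
a) If $t_1,\ldots,t_m$ are the midpoints of intervals $I_1,\ldots,I_m$ with disjoint interiors, then $\sum_{i<l}g(t_i-t_l)\le\frac{\pi^2}4\sum_i|I_i|^{-1}$.

\noindent b) Let $Z\subset\R$ be finite with gaps at least $1/\rho$, let $|\Im t|<\pi/2$, and let $u_0\in Z$ be nearest to $\Re t$. Then $\prod_{u\in Z}|\phi(t-u)|\ge e^{-\pi^2\rho/2}|\phi(t-u_0)|$.

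\noindent c) For each $\ep>0$ there are $\theta\in(0,1)$ and a positive integer $G$ such that the function $\tilde g(u)=\min\{g(u/\theta),G\}\mathbf 1_{|u|<G}$ satisfies
\[
\sum_{i\in\Z}\tilde g(u+i/\rho)\ge(1-\ep)\frac{\pi^2\rho}2-2G\qquad(u\in\R,\ \rho>0).
\]
\end{lemma}

\begin{proof}
a) By convexity, $g(t_i-t_l)$ is at most the average of $g(u-v)$ over $I_i\times I_l$. With $\chi=\sum_i\mathbf 1_{I_i}/|I_i|$, the sum is thus at most $\frac12\int\chi\,(g*\chi)\le\frac{\pi^2}4\int\chi^2$.

b) By \eqref{phi}, $|\phi(t-u)|\ge|\phi(\Re t-u)|$. The open intervals of length $1/\rho$ centered at the points $u\ne u_0$ are disjoint and omit $\Re t$. Convexity gives $\sum_{u\neq u_0}g(\Re t-u)\le\rho\int g$.

c) Choose $\theta,G$ with $\int\tilde g\ge(1-\ep)\pi^2/2$. The sum differs from $\rho\int\tilde g$ by at most the total variation of $\tilde g$, which is $2G$.
\end{proof}

The next lemma constructs a power series $z^jH(z)$ which is close to $z^j$ in $\ell^2$, yet exponentially small on $[0,1]$. It is the source of the sharp constant in the lower bound.

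\begin{lemma}\label{filter}
Let $0<\ep<1/2$. There is $C=C(\ep)$ such that, whenever $\nu\ge2$ and $\tau:=\nu^2/(4j)\le\ep$, there is a real power series $H(z)=1+\sum_{l\ge1}c_lz^l$ with
\begin{gather}
\sup_{|z|<1}|H(z)|\le e^{(1+6\ep)\tau},\qquad\text{hence}\qquad\sum_{l\ge1}c_l^2\le(2+O(\ep))\tau,\label{H1}\\
x^j|H(x)|\le C\nu^2e^{-\pi\nu/2}\qquad(0\le x<1),\label{H2}\\
|1+c_1+\cdots+c_l|+\tau^{-1}|c_{l+1}|+\tau^{-2}|c_{l+2}-c_{l+1}|\le C(1+\tau l)^{-2}\qquad(l\ge0).\label{H3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\mu$ be the measure on $(0,\nu)$ with density $\sqrt{\nu^2-y^2}/(\pi y)$. For $\sigma>0$ let
\[
V(\sigma)=\int\log\Big|\frac{\sigma+y}{\sigma-y}\Big|\,d\mu(y)=\int g\Big(\log\frac\sigma y\Big)d\mu(y).
\]
By dominated convergence $V(0+)=(\nu/\pi)\int g=\pi\nu/2$. The formula for the Hilbert transform of the semicircle gives
\[
V'(\sigma)=-\frac1{\pi\sigma}\,{\rm p.v.}\!\int_{-\nu}^\nu\frac{\sqrt{\nu^2-y^2}}{\sigma-y}\,dy=-1+\sqrt{(1-\nu^2/\sigma^2)_+}\,.
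\]
Hence $V(\sigma)\ge\pi\nu/2-\sigma$.

Define $y_1>y_2>\cdots$ by $\mu([y_i,\nu))=i$. Then $\sum y_i\le\int y\,d\mu=\nu^2/4$. Replacing $g$ by $\min(g,\log\nu)$ lowers $V$ by at most $(\nu/\pi)\int(g-\log\nu)_+\le C$. The truncated integrand has total variation at most $2\log\nu$, and $\#\{i:y_i\ge y\}$ differs from $\mu([y,\nu))$ by at most one. Integration by parts therefore gives
\begin{equation}\label{obstacle}
e^{-\sigma}\prod_i\Big|\frac{\sigma-y_i}{\sigma+y_i}\Big|\le C\nu^2e^{-\pi\nu/2}\qquad(\sigma>0).
\end{equation}
Put $w_i=y_i/(2j)$, so that $\sum w_i\le\tau/2$, and set
\[
\Phi(\omega)=(1+\ep\tau\omega)^{-5}\prod_i\frac{1-w_i\omega}{1+w_i\omega},\qquad
H(z)=\frac{\Phi(\omega)}{\Phi(1)},\qquad\omega=\frac{1+z}{1-z}.
\]
We have $|\Phi|\le1$ for $\Re\omega\ge0$, and $-\log\Phi(1)\le5\ep\tau+\sum2w_i/(1-w_i)\le(1+6\ep)\tau$. This proves \eqref{H1}. For $z=x\in[0,1)$ we have $x\le e^{-2/\omega}$, so \eqref{obstacle} with $\sigma=2j/\omega$ proves \eqref{H2}.

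For $\Re\omega\ge-1/\tau$ the infinite product has modulus at most $\prod(\tau+w_i)/(\tau-w_i)\le e^2$. So $|\Phi(\omega)|\le C(1+\tau|\omega|)^{-5}$ there. For $q\in\{-1,0,1\}$ and $l\ge0$, Cauchy's formula in the variable $\omega$ reads
\[
\big|[z^{l+q+1}](1-z)^qH\big|=\frac{2^{q+1}}{2\pi\Phi(1)}\Big|\int_{\Re\omega=0}\frac{\Phi(\omega)}{(\omega-1)^{q+2}}\Big(\frac{\omega+1}{\omega-1}\Big)^ld\omega\Big| .
\]
Move the contour to the line $\omega=(-1+iv)/\tau$, $v\in\R$. On this line
\[
\Big|\frac{\omega+1}{\omega-1}\Big|^l\le\exp\Big(-\frac{\tau l}{2(1+v^2)}\Big)\le\frac{C(1+v^2)^2}{(1+\tau l)^2},\qquad
\frac{|\Phi(\omega)|}{|\omega-1|^{q+2}}\le\frac{C\tau^{q+2}}{(1+v^2)^3}.
\]
The coefficient is thus at most $C\tau^{q+1}(1+\tau l)^{-2}$, which is \eqref{H3}.
\end{proof}

The following two lemmas deal with the first coefficients of $f_n$, in Cases II and I respectively.

\begin{lemma}\label{volume}
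Let $\ep,\delta\in(0,1)$. There is $C$ such that the following holds for $h\ge C$ and integers $h\le J\le h^3$. The real polynomials $p$ of degree less than $J$, with partial sums bounded by $\delta/2$ and with $|p|\le e^{-h}$ on $[0,1]$, form a subset of $\R^J$ of volume at least
\[
\exp\Big\{-(1+\ep)\frac{h^2}{\pi^2}\log\frac Jh-C(h^2+J)\Big\}.
\]
\end{lemma}

\begin{proof}
Take $G$ from Lemma \ref{green} c) for $\ep/3$. Let $0\le u\le2h$ and $\rho=(2+\ep)(u+2G)/\pi^2$. Require $p$ to vanish at $\phi(t)$ for all $t\in\rho^{-1}\Z\cap[-G,\log(2J/h)+G]$, and to vanish to order $\lceil5h\rceil$ at $1$. The number of these linear conditions is at most
\[
q(u)=(2+\ep)\pi^{-2}u\log(J/h)+Ch .
\]
They imply $|p|\le\sqrt Je^{-u}\|p\|_2$ on $[0,1]$. Indeed, on $[0,1-h/J]$ divide by the Blaschke product of the points $\phi(t)$, and use $g\ge\tilde g$ and the bound $|p|\le\sqrt J\|p\|_2$ on the unit circle. On $[1-h/J,1]$ apply Schwarz's lemma in the disc $|z-1|\le eh/J$, where $|p|\le\sqrt Je^{eh}\|p\|_2$.

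Let $\sigma_i\le\sqrt J$ be the singular values of the embedding of $(\R^J,\|\cdot\|_2)$ in $L^2[0,1]$, and let $p_i$ be the corresponding orthonormal coordinates of $p$. By the minimax principle, at most $q(u)$ of the $\sigma_i$ exceed $\sqrt Je^{-u}$. Put $h'=h+2\log J\le 2h$ and $r_i=\min(1,\sqrt Je^{-h'}/\sigma_i)$, and consider the ellipsoid $\mathcal K=\{\sum p_i^2/r_i^2\le J\}$. Expansion in Legendre polynomials gives $\sup_{[0,1]}|p|\le J\|p\|_{L^2[0,1]}$, so every $p\in\mathcal K$ has $|p|\le e^{-h}$ on $[0,1]$. For large $h$,
\[
-\log{\rm vol}\,\mathcal K\le\sum_i\log\frac1{r_i}\le\int_0^{h'}q(u)\,du\le(1+\ep)\frac{h^2}{\pi^2}\log\frac Jh+Ch^2 .
\]

The polynomials with partial sums bounded by $\delta/2$ form a parallelepiped $\mathcal P$ of volume $\delta^J$ and diameter at most $2\sqrt J$. Tile $\R^J$ by translates of $\mathcal P$. The tiles meeting $\mathcal K$ lie in the ball of radius $3\sqrt J$, so there are at most $C^J$ of them. One of them meets $\mathcal K$ in a set $\mathcal S$ of volume at least $C^{-J}{\rm vol}\,\mathcal K$. For any $p\in\mathcal S$, convexity and symmetry give $\frac12(\mathcal S-p)\subset\mathcal K\cap\mathcal P$, and the lemma follows.
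\end{proof}

\begin{lemma}\label{prefix}
For each $A>0$ there are an even $\ell$ and a polynomial $\Pi(x)=\sum_{j<\ell}\pi_jx^j$, with all $\pi_j$ in the support of $a$, such that $\Pi(x)>A|x|^\ell$ on $[-1,1]$.
\end{lemma}

\begin{proof}
The support contains numbers $\alpha>0>\beta$. Choose $b_i\in\{\alpha,\beta\}$ successively so that their partial sums are bounded by $\gamma=\alpha-\beta$. Let $\ell=2q+2m$, $S_m(x)=\sum_{i<m}x^{2i}$, and
\[
\Pi(x)=\alpha\sum_{j<2q}x^j+x^{2q}\sum_{i<m}(\alpha+b_ix)x^{2i}\ \ge\ \frac\alpha2(1-x^{2q})+x^{2q}(\alpha S_m(x)-\gamma).
\]
Fix $x_0\in(0,1)$ and $m_0$ with $\alpha S_{m_0}(x_0)\ge2\gamma$. Then fix $q$ so large that $\Pi\ge\alpha/4$ on $[-x_0,x_0]$ for all $m$. For $x_0\le|x|\le1$ and $m\ge m_0$ we have $\Pi(x)\ge\alpha m|x|^\ell/2$. Now take $m$ large.
\end{proof}

Let $\cD$ be the closed disc with diameter $[-1/2,1]$. On $\cD$ one has $|1-z|^2\le6(1-|z|)$.

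\begin{lemma}\label{disc}
Let $\Psi$ be a polynomial with $|\Psi|\le1$ on $\cD$.

\noindent a) Its zeros $x_i\in(0,1)$ satisfy $\sum(1-x_i)\le\frac32\log(1/|\Psi(0)|)$.

\noindent b) If $0<\sigma<1$, $h>0$ and $|\Psi|\le e^{-h}$ on $[1-\sigma,1-\sigma/2]$, then $|\Psi(y)|\le\exp\{-h\sigma/(15(1-y))\}$ for $0\le y\le1-\sigma$.
\end{lemma}

\begin{proof}
The map $\zeta=(1-z)/(z+1/2)$ takes $\cD$ to the right half-plane, and $0$ to $2$. Dividing out the zeros gives $|\Psi(0)|\le\prod(2-\zeta_i)/(2+\zeta_i)\le\exp(-\sum\zeta_i)$, which proves a).

In b), the image of the segment contains an interval $[w,2w]$ with $w\ge\sigma/3$. The function
\[
v(\zeta)=\int_w^{2w}\log\Big|\frac{\zeta+r}{\zeta-r}\Big|\frac{dr}r
\]
is harmonic in the half-plane off this interval, is at most $\pi^2/2$ on the interval, and vanishes on the boundary. By the maximum principle $\log|\Psi|\le-2hv/\pi^2$. Finally, at $z=y$ we have $v\ge2w/\zeta\ge w/(1-y)$.
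\end{proof}

\section{Proof of Theorem \ref{approx}}\label{sec-approx}

We change the law so that each coefficient acquires a small mean, which cancels the effect of the earlier fluctuations, and we compute the relative entropy of this change. It suffices to treat small $\ep$, and to obtain the factor $1+O(\ep)$ in place of $1+\ep$. We shall choose $\delta$, then a large $A$, then $M\ge1/\ep$. In Steps 1 and 2 the constants $C$ do not depend on $A$ or $M$.

\medskip\noindent{\bf Step 1: blocks.}
Define $\nu\le2h$ by $\pi\nu/2=(1+3\ep)h$. Put
\[
j_0=J,\qquad\tau_b=\frac{\nu^2}{4j_b}\le\frac1M,\qquad j_{b+1}=j_b+\lceil1/\tau_b\rceil,\qquad I_b=[j_b,j_{b+1})\cap\Z .
\]
We use the blocks with $j_b<N$. Since $j_{b+1}\ge(1+4/\nu^2)j_b$, their number $b_*$ satisfies
\begin{equation}\label{blocks}
b_*\le1+(1+O(\ep))\frac{h^2}{\pi^2}\log\frac NJ .
\end{equation}
Set $d_j=0$ for $j\ge N$. Let $H_b$ be the series of Lemma \ref{filter} for $j=j_b$. Define $\xi_j$ and $m_j$, for $J\le j<j_{b_*}$, recursively by
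\[
\Xi_b=\sum_{j\in I_b}\xi_jz^j,\qquad X_b=(H_b-1)\Xi_b,\qquad m_j=d_j+\sum_b[z^j]X_b,\qquad\xi_j=a_j-m_j .
\]
As $H_b(0)=1$, the number $m_j$ depends only on the $a_i$ with $i<j$. By construction,
\begin{equation}\label{shape}
\Delta\equiv\sum_bH_b\Xi_b\pmod{z^N}.
\end{equation}

Let $\cG_b$ be the event that the partial sums of $\Xi_b$ are bounded by $A\tau_b^{-1/2}$, and let $\cG=\bigcap_b\cG_b$. On $\cG_b$, summation by parts and \eqref{H3} give, for $j\ge j_b$,
\begin{equation}\label{local}
\big|[z^j]X_b\big|\le\frac{CA\tau_b^{1/2}}{(1+\tau_b(j-j_b))^2},\qquad
\Big|\sum_{i\le j}[z^i]H_b\Xi_b\Big|\le\frac{CA\tau_b^{-1/2}}{(1+\tau_b(j-j_b))^2}.
\end{equation}
The first bound uses only the partial sums of $\Xi_b$ of index less than $j$. If $b'\le b$ and $j\ge j_b$, then $u=\tau_{b'}(j-j_{b'})$ satisfies $u\ge b-b'$ and $\tau_{b'}/\tau_b=j_b/j_{b'}\le1+u$. Hence, as long as the bounds defining $\cG$ hold before time $j$ in the blocks $0,\ldots,b$,
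\begin{equation}\label{meanbd}
\sum_{b'\le b}\big|[z^j]X_{b'}\big|\le CA\tau_b^{1/2}\sum_{b'\le b}(1+b-b')^{-3/2}\le CA\tau_b^{1/2}\qquad(j\ge j_b).
\end{equation}

\medskip\noindent{\bf Step 2: the probability of $\cG$.}
Let $\mu$ be the law of $a$. Truncating, centering and rescaling the identity function gives a bounded $\psi$ with $\E\psi(a)=0$, $\E a\psi(a)=1$ and $\E\psi(a)^2\le1+\ep$. If $\delta$ is small and $|m|\le2\delta$, then $\mu_m=(1+m\psi)\mu$ is a probability measure with mean $m$, variance at most $1+\ep$ and fourth moment at most $C$. Moreover, under $\mu_m$ the function $\log(1+m\psi)$ has mean at most $(1+2\ep)m^2/2$ and variance at most $Cm^2$. Given $A$, we take $M$ so large that the right side of \eqref{meanbd} is at most $\delta$.

Suppose the blocks before $b$ have been drawn and that $\cG_0,\ldots,\cG_{b-1}$ hold. Let $Q_b'$ be the following law for block $b$. Draw $a_j$ from $\mu_{m_j'}$, successively in $j$, where $m_j'=m_j$ until the bound defining $\cG_b$ has been violated, and $m_j'=0$ afterwards. Under $Q_b'$ the variables $\xi'_j=a_j-m'_j$ are martingale differences, and they agree with $\xi_j$ up to and including the first violation. The inequalities of Doob and Burkholder give
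\[
q:=Q'_b(\cG_b^c)\le CA^{-4}.
\]
Let $Q_b=Q_b'(\,\cdot\,|\cG_b)$. If $V$ is centered under $Q'_b$, then by Cauchy--Schwarz
\begin{equation}\label{bias}
|\E_{Q_b}V|\le\frac{\sqrt q}{1-q}\|V\|_{L^2(Q'_b)}\le CA^{-2}\|V\|_{L^2(Q_b')}.
\end{equation}
The kernels $Q_b$ define a probability measure $Q$ with $Q(\cG)=1$. On $\cG$ we have $m'=m$ and $\xi'=\xi$.

Let $c_l$ be the coefficients of $H_b$. By orthogonality of the $\xi_j'$ and \eqref{H1}, for large $A$,
\[
\E_{Q_b}\|X_b\|_2^2\le\frac{1+\ep}{1-q}\,|I_b|\sum_{l\ge1} c_l^2\le2+O(\ep).
\]
Next, $\langle X_b,\sum_{b'<b}X_{b'}\rangle=\sum_{i\in I_b}\beta_i\xi_i$, where $\beta_i=\sum_{l\ge1}c_l[z^{i+l}]\sum_{b'<b}X_{b'}$ is determined by the earlier blocks. Since $\sum|c_l|\le C$, the estimate \eqref{meanbd}, restricted to $b'<b$, gives $|\beta_i|\le CA\tau_b^{1/2}$. So $\sum\beta_i\xi_i'$ has norm at most $CA$ in $L^2(Q_b')$, and by \eqref{bias} its $Q_b$-mean is at most $C/A$. Summing over $b$, we get for large $A$
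\begin{equation}\label{energyQ}
\E_Q\Big\|\sum_bX_b\Big\|_2^2\le(2+O(\ep))b_*,\qquad
\E_Q\sum_jm_j^2\le(2+O(\ep))b_*+C\sum_jd_j^2 .
\end{equation}

On $\cG_b$, the logarithm of the density of $Q_b$ with respect to $\mu^{\otimes I_b}$ is
\[
-\log(1-q)+\sum_{j\in I_b}\log(1+m_j'\psi(a_j)).
\]
Under $Q_b'$ the last sum has a compensator of at most $\frac{1+2\ep}2\sum_{I_b}(m_j')^2$. By \eqref{meanbd}, its martingale part has $L^2$ norm at most $C(A+(\sum_{I_b}d_j^2)^{1/2})$. Using \eqref{bias} and then \eqref{energyQ}, we obtain for large $A$
\[
\E_Q\log\frac{dQ}{d\P}\le\frac{1+2\ep}2\,\E_Q\sum_jm_j^2+\ep b_*+\sum_jd_j^2\le(1+O(\ep))b_*+C\sum_jd_j^2 .
\]
By Jensen's inequality, $\P(\cG)\ge\exp(-\E_Q\log(dQ/d\P))$. In view of \eqref{blocks}, this is the required probability.

\medskip\noindent{\bf Step 3: the bounds on $\cG$.}
Now $A$ and $M$ are fixed. As $\tau_b^{-1/2}=2\sqrt{j_b}/\nu$, summing the second bound of \eqref{local} shows that the $j$-th partial sum of $\sum_bH_b\Xi_b$ is bounded by $C\sqrt{\min(j,N)}/h$. By \eqref{shape} this bounds the partial sums of $\Delta$. It also gives
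\[
\Big|\Delta(x)-\sum_bH_b(x)\Xi_b(x)\Big|\le\frac{C\sqrt N}hx^N\qquad(0\le x<1).
\]
We have $|\Xi_b(x)|\le C\sqrt{j_b}\,x^{j_b}$. A weighted geometric mean of \eqref{H1} and \eqref{H2} gives $x^{j_b}|H_b(x)|\le Ch^2e^{-(1+\ep)h}x^{\ep j_b}$. Each dyadic interval $[2^i,2^{i+1})$ contains $O(h^2)$ of the $j_b$, so
\[
\sum_b|H_b(x)\Xi_b(x)|\le Ch^4e^{-(1+\ep)h}\sum_{i\ge0}2^{i/2}x^{\ep2^i}\le\frac{Ch^4e^{-(1+\ep)h}}{\sqrt{1-x}} .
\]
For large $h$ this proves \eqref{approxbd}.\qed

\section{Lower bound for Theorem \ref{window}}\label{sec-lower}

Let $N=2\lfloor n/6\rfloor$ and $F(x)=\sum_{j<N}a_jx^j$. The first $N$ coefficients will produce the zeros in $(-1,1)$, the last $N$ will produce the other zeros, and the middle ones will prevent additional zeros near $\pm1$.

\begin{prop}\label{end}
Let $k_+,k_-=k/4+O(1)$ be integers, let $\sigma\in\{-1,1\}$, and put $\sigma_\pm=\sigma(-1)^{k_\pm}$. For small $\ep>0$ there are $c_1,C_1>0$ such that for large $n$ the following hold with probability at least $\exp\{-(1+O(\ep))\kappa_n/2\}$.

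\noindent i) The partial sums of $F(x)$ and of $F(-x)$ are bounded by $C_1\sqrt n$.

\noindent ii) Let $R$ be any real polynomial divisible by $x^N$, with $\|R\|_1\le n^2$ and
\begin{equation}\label{Rcond}
\sigma_\pm R(\pm x)\ge-c_1\sqrt n\,x^N\qquad(0\le x\le1).
\end{equation}
Then $F+R$ has exactly $k_++k_-$ zeros in $[-1,1]$. They are simple, lie in $\cW$, and differ from $0$ and $\pm1$.
\end{prop}

\subsection{Deduction of the lower bound}

Write $k=k_++k_-+k_+^*+k_-^*$ with all four terms $k/4+O(1)$. Apply the proposition to $f_n$ with $k_\pm$ and $\sigma=1$. Apply it also to the reversed polynomial $f_n^*(x)=x^nf_n(1/x)$, with $k^*_\pm$ and $\sigma^*=(-1)^{k_++k_+^*}$. Since $k\equiv n\pmod2$, we have $\sigma^*_\pm=(\pm1)^n\sigma_\pm$. We may use the same $c_1,C_1$ in both applications.

For the middle coefficients we require, for both signs,
\begin{equation}\label{middle}
\Big|\sigma_\pm\sum_{i=N}^j(\pm1)^ia_i-\frac{6C_1(j-N+1)}{\sqrt n}\Big|\le\frac{c_1\sqrt n}2,\qquad N\le j\le n-N .
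\end{equation}
By Donsker's theorem, applied to the even and the odd indices, this has probability bounded away from zero. The three events are independent, so they hold together with probability at least $\exp\{-(1+O(\ep))\kappa_n\}$.

On their intersection, let $R=f_n-F$. Its coefficients are $O(\sqrt n)$, so $\|R\|_1\le n^2$. For $0\le x\le1$, summation by parts, \eqref{middle} and $n-2N\ge n/3$ give
\[
\sigma_\pm\sum_{j=N}^{n-N}a_j(\pm x)^j\ge-c_1\sqrt n\,x^N+2C_1\sqrt n\,x^{n-N}.
\]
By i) for $f_n^*$, the terms with $j>n-N$ have a sum of modulus at most $2C_1\sqrt n\,x^{n-N}$. Hence \eqref{Rcond} holds. The middle sums taken in reverse order satisfy the analogue of \eqref{middle} with signs $\sigma_\pm^*$ and error $c_1\sqrt n$, so the same argument applies to $f_n^*$. By ii), $f_n$ has exactly $k$ real zeros, all simple and in $\cW$. Letting $\ep\to0$ gives the lower bound.\qed

\subsection{Proof of Proposition \ref{end}}

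Replacing $a$ by $-a$ if necessary, we assume $\sigma=1$. We construct a target function $T$ with the desired zeros, force $F$ to be close to $T$, and count zeros. We write $s=1-|z|$ or $s=1-|x|$.

\medskip\noindent{\bf Step 1: a Blaschke product.}
Let $t_1=\log(n/k)$. Let $t_0=\log(4k)$ in Case I and $t_0=1$ in Case II. Put
\[
\rho=\frac{\max(k_+,k_-)}{t_1-t_0}\sim\frac k{4L},\qquad h_0=\frac{\pi^2\rho}2,\qquad h=(1+3\ep)h_0 .
\]
Thus $h\to\infty$ and $h=o(k)$. Let
\[
Z=\{t_0+i/\rho:0\le i<k_+\}\cup\{-t_0-i/\rho:0\le i<k_-\}.
\]
Define $B$ by $B(\phi(t))=\pm\prod_{u\in Z}\phi(t-u)$, the sign being chosen so that $B(0)>0$. Then $B(\pm1)=\sigma_\pm$. By Lemma \ref{green} b),
\begin{equation}\label{B1}
|B(\phi(t))|\ge c\rho^{-1}e^{-h_0}\qquad\text{if }|\Im t|\le1,\ {\rm dist}(t,Z)\ge1/(3\rho).
\end{equation}

Let $s_u=1-|\phi(u)|\ge k/n$ for $u\in Z$. For $|z|\le 1$, the factor of $B(z)$ indexed by $u$ has modulus at least $|s-s_u|/(s+s_u)$. Since $\sum1/s_u\le C\rho n/k=o(n)$,
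\begin{equation}\label{B2}
|B(z)|\ge\exp\Big(-3s\sum_u s_u^{-1}\Big)=e^{-o(n)s}\qquad\text{if }0\le s\le k/(2n).
\end{equation}
By reflection, $|B|\le e^{o(k)}$ on the circle of radius $(1-k/(2n))^{-1}$. Cauchy's estimates and $\log n=o(k)$ then give
\begin{equation}\label{Btail}
\sum_{j\ge N/3}\big|[z^j]B\big|\le e^{-ck}.
\end{equation}
In Case I we also have $s_u\le1/(2k)$ and $\sum s_u\le C\rho/k\to0$, so
\begin{equation}\label{B3}
|B(z)|\ge e^{-o(1)/s}\quad\text{if }s\ge1/k,\qquad\qquad\|B-1\|_2^2=2-2B(0)\to0 .
\end{equation}

\medskip\noindent{\bf Step 2: the target.}
Take $M,\delta$ from Theorem \ref{approx}, and let $J=\lceil Mh^2\rceil$. We may assume $\delta<1$. In Case II decrease $\delta$ so that the density of $a$ is bounded below on $[-2\delta,2\delta]$, and set $\ell=0$ and $\tilde\Pi=0$.

In Case I, let $C_2$ be a constant specified in Step 6; it depends only on $\ep$ and the law. Lemma \ref{prefix} gives $\ell$, $\Pi$ and $c_0>0$ with $\Pi(x)\ge C_2|x|^\ell+3c_0$ on $[-1,1]$. The event $\sum_{j<\ell}|a_j-\pi_j|\le c_0$ has a positive probability independent of $n$. We condition on values $a_0,\ldots,a_{\ell-1}$ in this event; all estimates below are uniform in these values. Let $\tilde\Pi$ be the Taylor polynomial of degree $\ell-1$ of $(\sum_{j<\ell}a_jz^j)/B(z)$. By \eqref{B3} its coefficients are $a_j+o(1)$, so
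\begin{equation}\label{Pi}
\tilde\Pi(x)\ge C_2|x|^\ell+c_0\qquad(-1\le x\le1).
\end{equation}

In both cases, with a small constant $\gamma>0$, define
\[
U(z)=\gamma\sum_{0\le j<N/4}\frac{z^{2j}}{\sqrt{j+1}},\qquad W=\tilde\Pi+z^\ell U,\qquad T=BW=\sum_{j\ge0}d_jz^j .
\]
Then $d_j=a_j$ for $j<\ell$, and
\begin{equation}\label{W}
W(x)\ge c\min(s^{-1/2},\sqrt n)\quad(-1\le x\le1),\qquad|W(z)|\le Cs^{-1/2}\quad(|z|<1).
\end{equation}
On the unit circle $|B|=1$, and summation by parts gives $|U(e^{iv})|\le C\gamma|\sin v|^{-1/2}$ with $C$ absolute. Hence for $j\ge\ell$,
\[
|d_j|\le\|(B-1)\tilde\Pi\|_2+\frac1{2\pi}\int_0^{2\pi}|U(e^{iv})|\,dv\le\delta,
\]
once $\gamma$ is small and $n$ is large. Also $\sum d_j^2=\|W\|_2^2=O(\log n)$. The partial sums of $T(\pm z)$ of index less than $N$ are bounded by
\begin{equation}\label{Tsums}
C\int_0^{2\pi}|\sin v|^{-1/2}\min(n,|\sin v|^{-1})\,dv\le C\sqrt n .
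\end{equation}
Finally, $\deg W\le2N/3$ and $\|W\|_1\le C\sqrt n$. So by \eqref{Btail}, the tail $T^>=\sum_{j\ge N}d_jz^j$ satisfies $\|T^>\|_1\le1$.

\medskip\noindent{\bf Step 3: approximation.}
Write
\[
\Delta(z)=\sum_{j<N}(a_j-d_j)z^j=z^\ell\big(\Delta_0(z^2)+z\Delta_1(z^2)\big).
\]
The polynomials $\Delta_0,\Delta_1$ are independent, and each has $N'=(N-\ell)/2$ coefficients.

In Case I we have $J=o(n)$, and we apply Theorem \ref{approx} to $y^J\Delta_i(y)$. In Case II we apply Lemma \ref{volume} to the first $\min(J,N')$ coefficients of $\Delta_i$, each of which has a density bounded below on $[-\delta,\delta]$, and Theorem \ref{approx} to the remaining coefficients, if any. Now $\log(n/h^2)\sim L$ in Case I and $\log(n/h)\sim L$ in Case II, while $h^2+\log n=o(\kappa_n)$. So in both cases the resulting events hold for $i=0$ and $i=1$ with probability at least
\[
\exp\{-2(1+O(\ep))h^2L/\pi^2\}=\exp\{-(1+O(\ep))\kappa_n/2\}.
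\]
We work on these events from now on.

The $j$-th partial sum of $\Delta_i$ is bounded by $C(1+\sqrt j/h)$. Together with \eqref{Tsums} this proves i). It also gives
\begin{equation}\label{D1}
|\Delta_i(y)|\le\frac{C|1-y|}{(1-|y|)^{3/2}}\quad(|y|<1),\qquad\sup_{[-1,1]}|\Delta|=o(\sqrt n).
\end{equation}
Moreover, by \eqref{approxbd} and Lemma \ref{volume},
\begin{equation}\label{D2}
|\Delta_i(y)|\le\frac{2y^{-J}e^{-h}}{\sqrt{1-y}}+\frac{C\sqrt n}hy^{N'}\qquad(0<y<1),
\end{equation}
where in Case II the factor $y^{-J}$ may be omitted. The constants $C$ in \eqref{D1} and \eqref{D2} do not depend on $\ell$. Let $s_*=\ep h_0/(4J)$ in Case I; this is of order $1/h$, so $ks_*\to\infty$. Let $s_*=1$ in Case II. Then for real $x$,
\begin{equation}\label{D3}
|\Delta(x)|\le Ce^{-(1+2\ep)h_0}s^{-1/2}+o(\sqrt n)\,|x|^N\qquad(0<s\le s_*).
\end{equation}

Let $R$ be as in ii), and put $\Theta=F+R-T=\Delta+R-T^>$. For every fixed $c'>0$,
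\begin{equation}\label{far}
|R(z)|+|T^>(z)|+\sqrt n\,|z|^N\le e^{-ck}\qquad\text{if }s\ge c'k/n .
\end{equation}

\medskip\noindent{\bf Step 4: the range $k/(2n)\le s\le s_*$.}
Here $|\Theta(x)|\le Ce^{-(1+2\ep)h_0}s^{-1/2}$, by \eqref{D3} and \eqref{far}. By \eqref{B1} and \eqref{W}, it follows that $|\Theta|<|T|$ at each $x=\phi(t)$ in this range with ${\rm dist}(t,Z)\ge1/(3\rho)$. So $F+R$ does not vanish at these points.

Fix $u\in Z$. On the disc $|t-u|\le1/2$, the quantity $1-|\phi(t)|$ is comparable to $s_u$, and \eqref{phi}, \eqref{D1} and \eqref{far} give $|\Theta(\phi(t))|\le Cs_u^{-1/2}$. The real diameter of this disc lies in the present range, so there $|\Theta|\le Ce^{-(1+2\ep)h_0}s_u^{-1/2}$. In either half-disc, the harmonic measure of the diameter from points with $|t-u|\le1/(3\rho)$ is $1-o(1)$. By the two-constants theorem,
\[
|\Theta(\phi(t))|\le e^{-(1+\ep)h_0}s_u^{-1/2}\qquad\text{for }|t-u|\le1/(3\rho).
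\]
On this small disc $|W(\phi(t))|\ge cs_u^{-1/2}$, by \eqref{W} and Cauchy's estimate for the derivative. So $T\circ\phi$ has exactly one zero in it, and by \eqref{B1} we have $|T|>|\Theta|$ on its boundary. By Rouch\'e's theorem, $(F+R)\circ\phi$ has exactly one zero in the small disc. This zero is simple, and it is real by conjugation symmetry.

We have found exactly $k_++k_-$ zeros in this range. None is at $0$, and in Case I they satisfy $s\le1/k$. It remains to show that there are no others.

\medskip\noindent{\bf Step 5: the range $s\le k/(2n)$.}
Here $T$ has sign $\sigma_+$ near $1$ and $\sigma_-$ near $-1$. By \eqref{B2} and \eqref{W},
\[
|T(x)|\ge c\sqrt n\,(1+ns)^{-1/2}e^{-o(n)s}\ge2c_1\sqrt n\,|x|^N
\]
for some $c_1>0$. This defines $c_1$, and shows that $T^>=o(|T|)$. We also have $\Delta=o(|T|)$, uniformly in this range. For $s\le1/n$ this follows from \eqref{D1}. For $s\ge1/n$ it follows from \eqref{D3}, because \eqref{B1} and \eqref{W} give $|T|\ge c\rho^{-1}e^{-h_0}s^{-1/2}$ there. By \eqref{Rcond},
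\[
{\rm sgn}(T)\,(F+R)\ge(1-o(1))|T|-c_1\sqrt n\,|x|^N>0 .
\]

\medskip\noindent{\bf Step 6: the range $s>s_*$.}
This range occurs only in Case I. By \eqref{D1}, $(1-y)^2\Delta_i(y)$ is bounded by a constant on $\cD$. By \eqref{D2}, for large $n$ it is bounded by $e^{-h_0}$ on $[1-s_*,1-s_*/2]$. Since $h_0s_*$ is bounded below, Lemma \ref{disc} b) gives $|\Delta_i(y)|\le C(1-y)^{-2}e^{-c/(1-y)}$ for $0\le y\le1-s_*$. Hence
\[
|\Delta(x)|\le C_2|x|^\ell e^{-c/s}\qquad(s\ge s_*),
\]
with $C_2$ and $c$ independent of $\ell$. This is the constant $C_2$ used in Step 2. On the other hand, \eqref{B3}, \eqref{Pi} and $1/s_*=o(k)$ give
\[
|T(x)|\ge e^{-o(1)/s}(C_2|x|^\ell+c_0)\ge|\Delta(x)|+e^{-o(k)} .
\]
By \eqref{far}, $|T|>|\Theta|$ in this range.\qed

\section{Proof of Theorem \ref{ball}}\label{sec-ball}

Define vectors $V_j=(\sqrt{1-x_i^2}\,x_i^j/r_i)_{i\le m}$ and matrices $\Gamma_j=\sum_{l\ge j}V_lV_l^{\mathsf T}$. The event in question implies $|\sum_{j<N}a_jV_j|^2\le m$. Cauchy's determinant formula and the assumption on $r_i$ give
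\begin{equation}\label{cauchy}
\det\Gamma_0=e^{-2\cE}\prod_ir_i^{-2},\qquad(\Gamma_N)_{ii}=x_i^{2N}/r_i^2\le1 .
\end{equation}

Let $a'$ be an independent copy of $a$, and let $\sigma$ be an independent uniform sign. Then $\frac12(a+a')+\frac12\sigma(a-a')$ has the law of $a$. Put $b=\frac12(a-a')\mathbf 1_{|a-a'|\le K_1}$, with $K_1$ so large that $\E b^2>0$. We may thus write $a_j=u_j+\sigma_jb_j$, where the pairs $(u_j,b_j)$ are i.i.d., the $b_j$ are bounded, and the signs $\sigma_j$ are independent of these pairs. (When $|a-a'|>K_1$, take $u=a$.) Let $\eta=\min(1,\ep\E b^2/2)$ and $\gamma_j=b_j^2+\eta$. Define, for $j=N-1,\ldots,0$,
\[
\Sigma_N=I+\eta\Gamma_N,\qquad\Sigma_j=\Sigma_{j+1}+\gamma_jV_jV_j^{\mathsf T},\qquad q_j=V_j^{\mathsf T}\Sigma_{j+1}^{-1}V_j .
\]
Then $\Sigma_j\ge\eta\Gamma_j$. With $X={\rm diag}(x_i)$ we have $\Gamma_{j+1}=X\Gamma_jX$, so
\[
\eta q_j\le V_j^{\mathsf T}\Gamma_{j+1}^{-1}V_j=\frac{\det\Gamma_j}{\det\Gamma_{j+1}}-1=\prod_ix_i^{-2}-1 .
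\]
By taking $\tau_0$ small we can therefore make all the $q_j$ as small as we wish.

Let $G_j(w)=\exp(-\frac12w^{\mathsf T}\Sigma_j^{-1}w)$ and $y=V_j^{\mathsf T}\Sigma_{j+1}^{-1}w$. The Sherman--Morrison formula gives
\[
G_j(w)=G_{j+1}(w)\exp\Big(\frac{\gamma_jy^2}{2(1+\gamma_jq_j)}\Big).
\]
For small $q_j$ we have $b_j^2\le\gamma_j/(1+\gamma_jq_j)$. Since $\cosh v\le e^{v^2/2}$, averaging over $\sigma_j$ yields
\[
\E_{\sigma_j}G_{j+1}(w+\sigma_jb_jV_j)=G_{j+1}(w)\,e^{-b_j^2q_j/2}\cosh(b_jy)\le e^{-b_j^2q_j/2}\,G_j(w).
\]
We apply this for $j=N-1,\ldots,0$. As $G_0\le1$, and $G_N(w)\ge e^{-m/2}$ when $|w|^2\le m$, the probability in the theorem is at most
\begin{equation}\label{kalman}
e^{m/2}\,\E\exp\Big(-\frac12\sum_{j<N}b_j^2q_j\Big).
\end{equation}

Write $b_j^2=(1-\ep)\gamma_j+\zeta_j$. The variables $\zeta_j=\ep b_j^2-(1-\ep)\eta$ are bounded and have positive mean, so $\E e^{-q\zeta_j/2}\le1$ for all small $q\ge0$. Since $q_j$ depends only on the $b_l$ with $l>j$, we get $\E\exp(-\frac12\sum\zeta_jq_j)\le1$. Also, by \eqref{cauchy} and Hadamard's inequality,
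\[
\exp\Big(\sum_j\gamma_jq_j\Big)\ge\prod_j(1+\gamma_jq_j)=\frac{\det\Sigma_0}{\det\Sigma_N}\ge\Big(\frac\eta2\Big)^me^{-2\cE}\prod_ir_i^{-2}.
\]
Substituting these two bounds in \eqref{kalman} proves the first assertion.

For the second we use a theorem of Rudelson and Vershynin \cite[Theorem 1.1]{RV}: if a random vector has independent coordinates with densities bounded by $K_2$, then its orthogonal projection on any $m$-dimensional subspace has a density bounded by $(CK_2)^m$, with $C$ absolute. Let $N'>N$. By \eqref{cauchy} and Markov's inequality, $|\sum_{N\le j<N'}a_jV_j|^2\le2m$ with probability at least $1/2$. By independence, the probability in the theorem is at most
\[
2\,\P\Big(\Big|\sum_{j<N'}a_jV_j\Big|^2\le6m\Big)\le C^m\det\Big(\sum_{j<N'}V_jV_j^{\mathsf T}\Big)^{-1/2},
\]
because the ball of radius $\sqrt{6m}$ in $\R^m$ has volume at most $C^m$. Let $N'\to\infty$, and use \eqref{cauchy} and $\min(1,v)\le v^{1-\ep}$.\qed

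\section{Upper bound for Theorem \ref{window}}\label{sec-upper}

Fix $0<\ep<1/10$. Take $\theta,G,\tilde g$ from Lemma \ref{green} c), and an integer $A\ge2G/\ep$. In this section
\[
\rho=\frac kL,\qquad r=\frac{\ep k}{100n},\qquad D=\frac{e^{-A}nr}6,\qquad Y(t)=\sech(t/2)\,f_n(\phi(t)).
\]
A star refers to the reversed polynomial $f_n^*$. We call an event \emph{negligible} if, for every fixed $M$, its probability is eventually at most $e^{-M\kappa_n}$.

\begin{lemma}\label{good}
Let $Q=\int_\R|Y(u+i\theta\pi/2)|\,du$. Let $\cG$ be the event that $Q\le k\rho^2$, $Q^*\le k\rho^2$ and $\|f_n\|_1\le n^3$. Then $\cG^c$ is negligible.
\end{lemma}

\begin{proof}
Write $Y(u+i\theta\pi/2)=\sum_j a_j\chi_j(u)$. By \eqref{phi}, $|\chi_j(u)|\le C\exp(-|u|/2-cje^{-|u|})$. Hence $\int|\chi_j|\le C(j+1)^{-1/2}$ and $\sum_{j\le n}|\chi_j(u)|^2\le C\min(1,ne^{-|u|})$. The second bound gives $\E Q\le C\log n$. By the first, the $j$-th increment of the Doob martingale of $Q$ has modulus at most $C(|a_j|+1)(j+1)^{-1/2}$. So by \eqref{law}, for small $c$,
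\[
\E e^{cQ}\le\exp\Big(c\,\E Q+C\sum_{j\le n}\frac1{j+1}\Big)\le n^C .
\]
Also $\E e^{\lambda\|f_n\|_1}\le C^n$. Markov's inequality finishes the proof, since $k\rho^2/\kappa_n\to\infty$.
\end{proof}

Put $\Lambda(t)=\min\{D,\log^+(1/|Y(t)|)\}$. Call a finite set $Z\subset\R$ \emph{admissible} if $1-|\phi(t)|\ge e^{-A}r/2$ for all $t\in Z$ and, in Case I, $\sum_{t\in Z}(1-|\phi(t)|)\le\tau_0$, with $\tau_0$ from Theorem \ref{ball}. Write $\cE(Z)$ for the energy of $\phi(Z)$.

\begin{lemma}\label{moment}
For large $n$ and nonrandom admissible sets $Z,Z^*$,
\[
\E\Big[\mathbf 1_{\cG}\exp\Big\{(1-2\ep)\Big(\sum_{t\in Z}\Lambda(t)+\sum_{t\in Z^*}\Lambda^*(t)\Big)\Big\}\Big]\le C^{|Z|+|Z^*|}e^{\cE(Z)+\cE(Z^*)} .
\]
\end{lemma}

\begin{proof}
Let $N=\lceil n/2\rceil$, and define $\Lambda_0$ like $\Lambda$, using only the coefficients $a_j$ with $j<N$. For $t\in Z$ we have $n^3|\phi(t)|^N\le n^3e^{-3D/2}\le e^{-D}$. So $\Lambda(t)\le\Lambda_0(t)+\log2$ on $\cG$. The functions $\Lambda_0$ and $\Lambda_0^*$ are independent, and it suffices to treat one of them.

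Let $q_t\in[0,D]$, $t\in Z$, be integers. Apply Theorem \ref{ball} to the points with $q_t\ge1$, with radii $e^{-q_t}$. Passing to a subset does not increase the energy, so
\[
\P\big(\lfloor\Lambda_0(t)\rfloor=q_t\text{ for all }t\in Z\big)\le C^{|Z|}\exp\Big(\cE(Z)-(1-\ep)\sum_t q_t\Big).
\]
Multiply by $\exp\{(1-2\ep)\sum(q_t+1)\}$ and sum over $(q_t)$.
\end{proof}

\begin{lemma}\label{center}
The event that $f_n$ has at least $\ep k$ zeros within distance $r$ of $1$ is negligible. The same holds at $-1$.
\end{lemma}

\begin{proof}
On $\cG$ we have $|f_n|\le n^3e^{9nr}$ on the circle $|z-1|=9r$. If there are $\ep k$ zeros as stated, then dividing them out and using the maximum principle gives
\[
|f_n(x)|\le n^3e^{9nr}2^{-\ep k}\le e^{-\ep k/2}\le e^{-D}\qquad(1-3r\le x\le1-r).
\]
The preimage of this interval under $\phi$ contains an interval of length one. Divide the latter into $m=\lfloor D/\pi^2\rfloor$ equal parts, and let $Z$ be the set of their midpoints. This set is admissible, since $mr=O(k^2/n)\to0$ in Case I. By Lemmas \ref{green} a) and \ref{moment}, the probability that $\cG$ holds and $\Lambda=D$ on $Z$ is at most $C^m\exp(\pi^2m^2/4-mD/2)\le e^{-ck^2}$. The proof at $-1$ is the same.
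\end{proof}

Let $\mathcal T=\{t\in\R:\phi(t)\in\cW,\ 1-|\phi(t)|\ge r/2\}$. This set consists of at most two intervals, of total length $2L+O(1)$. We take two copies of the real line, one for $Y$ and one for $Y^*$. For a shift $u\in\{0,\ldots,A-1\}$, cut both lines at the points of $u+A\Z$. The pieces that meet $\mathcal T$ are called \emph{cells}; there are $4L/A+O(1)$ of them. The \emph{core} of a cell consists of its points at distance at least $G$ from both ends.

A \emph{configuration} is a shift, together with an integer $0\le m_I\le kL^{-1/4}$ for each cell $I$, such that $\sum m_I\le k$. Its \emph{weight} is $S=\sum_Im_I^2/A$. It is \emph{realized} if the core of each cell $I$ contains at least $m_I$ distinct zeros of the corresponding function $Y$ or $Y^*$.

\begin{lemma}\label{config}
For each fixed $\gamma>0$, the probability that some configuration of weight at least $\gamma k^2/(4L)$ is realized is at most $\exp\{-((1-8\ep)\gamma-o(1))\kappa_n\}$.
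\end{lemma}

\begin{proof}
There are at most $C^k=e^{o(\kappa_n)}$ configurations, so we may fix one. Divide each cell $I$ into $m_I$ equal parts, and let $Z_I$ be the set of their midpoints. Let $Z$ and $Z^*$ be the unions of the $Z_I$ on the two lines. In Case I the values of $1-|\phi|$ on successive cells decrease geometrically from $O(1/k)$, so their sum over $Z$ or $Z^*$ is $O(L^{-1/4})$. Thus both sets are admissible. By Lemma \ref{green} a),
\begin{equation}\label{ES}
\cE(Z)+\cE(Z^*)\le\pi^2S/4 .
\end{equation}

Suppose that $\cG$ holds and the configuration is realized. Consider a cell $I$ on the first line, and let $u_1,\ldots,u_{m_I}$ be zeros of $Y$ in its core. The product $\prod_l\phi((t-u_l)/\theta)$ has modulus one on the boundary of the strip $|\Im t|\le\theta\pi/2$. Divide $Y$ by this product and apply Poisson's formula for the strip. For $t\in I$ this gives
\[
|Y(t)|\le M_I\exp\Big(-\sum_l\tilde g(t-u_l)\Big),\qquad
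M_I=1+\sup_{t\in I}\int_\R\frac{|Y(u+i\theta\pi/2)|}{\pi\theta\cosh((t-u)/\theta)}\,du .
\]
The sum in the exponent is at most $Gm_I\le D$, so $\Lambda(t)\ge\sum_l\tilde g(t-u_l)-\log M_I$. Sum over $t\in Z_I$. As each $u_l$ lies in the core, Lemma \ref{green} c) gives
\[
\sum_{t\in Z_I}\Lambda(t)\ge(1-\ep)\frac{\pi^2}2\,\frac{m_I^2}A-2Gm_I-m_I\log M_I .
\]
The same holds on the second line.

On $\cG$ we have $\sum_IM_I\le C(L+Q+Q^*)\le Ck\rho^2$. For $m\ge1$ and $M\ge1$,
\[
m\log M\le m\log(m\rho^2)+M\rho^{-2}\le\ep m^2/A+Cm\log\rho+M\rho^{-2}.
\]
Hence $\sum_Im_I\log M_I\le\ep S+Ck\log\rho$, and
\[
\sum_{t\in Z}\Lambda(t)+\sum_{t\in Z^*}\Lambda^*(t)\ge(1-2\ep)\frac{\pi^2}2S-Ck\log\rho .
\]
By Lemma \ref{moment}, \eqref{ES} and Markov's inequality, this occurs together with $\cG$ with probability at most
\[
\exp\Big\{\frac{\pi^2}4S-(1-2\ep)^2\frac{\pi^2}2S+Ck\log\rho\Big\}\le\exp\Big\{-(1-8\ep)\frac{\pi^2}4S+Ck\log\rho\Big\}.
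\]
Since $k\log\rho=o(\kappa_n)$ and $\cG^c$ is negligible, the lemma follows.
\end{proof}

To finish the proof of the upper bound, note first that a core containing more than $kL^{-1/4}$ zeros gives a realized configuration of weight at least $ck^2/\sqrt L$. By Lemma \ref{config}, this event is negligible. Exclude it, together with the events of Lemma \ref{center}.

Suppose now that $f_n$ has at least $k$ distinct zeros in $\cW$, and select $k$ of them. At least $(1-2\ep)k$ of these correspond to zeros of $Y$ or $Y^*$ in $\mathcal T$. A point of $\mathcal T$ lies outside the cores for at most $2G\le\ep A$ shifts. So for some shift, at least $(1-3\ep)k$ of the selected zeros lie in cores. Their counts $m_I$ form a realized configuration, and by Cauchy--Schwarz
\[
S\ge\frac{(1-3\ep)^2k^2}{4L+O(1)} .
\]
Apply Lemma \ref{config} and let $\ep\to0$.\qed

\section{Proof of Theorems \ref{main} and \ref{location}}\label{sec-end}

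\begin{proof}[Proof of Theorem \ref{main}]
Part b) is Case II of Theorem \ref{window}, and the lower bound in part a) is contained in Case I.

For the upper bound in a), assume (G) and $f_n\not\equiv0$. Let $p$ be $f_n$ divided by the largest possible power of $x$. Then $|p(0)|\ge1/K_0$, and $|(1-z)^2p(z)|\le6K_0$ on $\cD$. By Lemma \ref{disc} a), the zeros of $f_n$ in $(0,1)$ satisfy $\sum(1-x)\le C$. The same applies to $f_n(-x)$ and $f_n^*(\pm x)$. So the sum of $s(x)$ over all distinct real zeros is at most $C$, and at most $Ck/K$ of them lie outside $\cW$. Given $\ep>0$, take $K\ge \max(1,C/\ep)$. If $\cN_n\ge k$, then at least $(1-\ep)k$ zeros lie in $\cW$. Apply Theorem \ref{window} with $\lceil(1-\ep)k\rceil$ in place of $k$, and let $\ep\to0$.

The upper bounds were proved for $\P(\cN_n\ge k)$, with no parity restriction. This probability is at least $\max(p_{n,k},p_{n,k+1})$, which gives the last assertion.
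\end{proof}

\begin{proof}[Proof of Theorem \ref{location}]
Let $p=(\beta-\alpha)/4$ and $\eta>0$. The set in the statement corresponds to an interval $\mathcal J$ of length $4pL+O(1)$ on one of the two lines of Section \ref{sec-upper}. Suppose that $\cN_n=k$, and that the proportion $q$ of the zeros in $\mathcal J$ satisfies $|q-p|\ge\eta$. Then
\[
\frac{q^2}p+\frac{(1-q)^2}{1-p}=1+\frac{(q-p)^2}{p(1-p)}\ge1+4\eta^2 .
\]
Fix a small $\ep$, and in part a) choose $K$ as in the preceding proof. As at the end of Section \ref{sec-upper}, outside a negligible event there is a shift for which all but $4\ep k$ zeros lie in cores, and no core contains more than $kL^{-1/4}$ zeros. Apply Cauchy--Schwarz separately to the cells contained in $\mathcal J$ and to the other cells. If $\ep$ is small in terms of $\eta$ and $p$, this shows that the configuration of core counts has weight at least $(1+2\eta^2)k^2/(4L)$ for large $n$. By Lemma \ref{config}, after decreasing $\ep$ if necessary, the event under consideration has probability at most $e^{-(1+\eta^2)\kappa_n}$ for large $n$. By Theorem \ref{main} this is $o(p_{n,k})$.
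\end{proof}

\end{document}
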